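# Matrix Rigidity at Almost Linear Rank and Super-Linear Lower Bounds for Series-Parallel Linear Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** A matrix is *rigid* if it is far, in Hamming distance, from every matrix of low rank. Valiant introduced this notion in 1977 as a route to super-linear lower bounds for two kinds of linear circuits: series-parallel circuits and circuits of logarithmic depth. Over fixed finite fields both problems have remained open, even for matrices constructed in polynomial time with an NP oracle.

We solve the series-parallel problem for this notion of explicitness. Over every finite field, a polynomial-time algorithm with an NP oracle outputs, for infinitely many $n$, an $n\times n$ matrix that requires series-parallel linear circuits of size $\Omega(n\log\log n/\log\log\log n)$. In the same sense, we construct matrices that need more than $n^{1.02}$ changes to reach rank $n/2^{O(\sqrt{\log n})}$. At this rank, previous constructions give only $n^{1+o(1)}$.

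The proof is a win-win argument that runs over many matrix sizes. Its main component is a recursive nondeterministic test for identities between compressed matrices, which uses Behrend's progression-free sets.

## 1 Introduction

Can we efficiently write down a linear map that is hard to compute? Almost all $n\times n$ matrices over $\mathbb F_2$ need linear circuits of size $\Theta(n^2/\log n)$, but the known bounds for explicit matrices are linear in $n$ (see [GKW21]). Valiant [Val77] proposed to approach the question through the *rigidity*
$$\mathcal R_M(\rho)=\min\{|S| : \operatorname{rank}(M-S)\le\rho\},$$
where $|S|$ is the number of nonzero entries of $S$. Rigidity $\omega(n)$ at rank $\Omega(n)$ rules out series-parallel linear circuits of linear size, whatever their depth. Rigidity $n^{1+\Omega(1)}$ at rank $\omega(n/\log\log n)$ rules out linear circuits of linear size and logarithmic depth.

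The classical explicit bound is $\Omega((n^2/\rho)\log(n/\rho))$ [Fri93, SSS97]. Recent explicit improvements [Alm26, Char26] concern ranks up to about $\sqrt n$. Random Toeplitz matrices have rigidity $\Omega(n^3/(\rho^2\log n))$ for $\rho\ge\sqrt n$ [GT18], which gives a construction in exponential time with an NP oracle. When $\rho=n^{1-o(1)}$, none of these results gives more than $n^{1+o(1)}$.

Alman and Chen [AC19] showed that polynomial time with an NP oracle suffices to go far beyond the classical bound at low rank. Bhangale, Harsha, Paradise and Tal [BHPT20] strengthened their result to rigidity $\Omega(n^2)$ at rank roughly $n^{1/\log\log n}$. Both works use a fast algorithm for counting the nonzero entries of a low-rank matrix, and that algorithm confines them to small rank.

A related problem asks for lower bounds on linear data structures with linearly many queries and nearly maximal space. Only constant query-time bounds are known there, and strong bounds imply circuit lower bounds [DGW19, Vio19]. See also [GG26] for a recent discussion of Valiant's model.

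### 1.1 Our Results

Fix a finite field $\mathbb F$. An *$\mathsf{FP}^{\mathsf{NP}}$ family* is a sequence of matrices $M_n\in\mathbb F^{n\times n}$ printed, on input $1^n$, by a deterministic polynomial-time algorithm with an NP oracle.

**Theorem 1.1 (Rigidity at Almost Linear Rank).** *There is an $\mathsf{FP}^{\mathsf{NP}}$ family such that, for infinitely many $n$,*
$$\mathcal R_{M_n}\Big(n/2^{400\sqrt{\log n}}\Big)>n^{1.02}.$$

Our second theorem reaches rank $(1-\gamma)n$, provided that the low-rank part has a sparse left factor.

**Theorem 1.2 (Linear Data Structures with Nearly Maximal Redundancy).** *Fix a rational $\gamma\in(0,1)$ and let $c=\gamma/30000$. There is an $\mathsf{FP}^{\mathsf{NP}}$ family such that, for infinitely many $n$, there is no representation*
$$M_n=E+AV$$
*in which $A$ has $\lfloor(1-\gamma)n\rfloor$ columns and every row of $E$ and of $A$ has at most $2^{c\sqrt{\log n}}$ nonzero entries.*

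In other words, suppose that we store $x$ together with $(1-\gamma)n$ linear forms in $x$. Then some coordinate of $M_nx$ is not a linear combination of $2^{c\sqrt{\log n}}$ stored values. With $n$ additional forms, one stored value would suffice.

In a *linear circuit*, each gate computes a linear combination of two earlier nodes, and the size is the number of gates. Following [GKW21], the circuit is *series-parallel* if its nodes have labels $\ell(v)\in\mathbb N$ that increase along wires, and no two wires $(u,v),(u',v')$ satisfy $\ell(u)<\ell(u')<\ell(v)<\ell(v')$. This includes the class studied in [Val77, Cal08].

**Corollary 1.3 (Super-Linear Lower Bound for Series-Parallel Circuits).** *There is an $\mathsf{FP}^{\mathsf{NP}}$ family such that, for infinitely many $n$, every series-parallel linear circuit over $\mathbb F$ computing $x\mapsto M_nx$ has size*
$$\Omega\!\left(\frac{n\log\log n}{\log\log\log n}\right).$$

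These results are unconditional. They use an NP oracle, they hold infinitely often, and they do not settle Valiant's problem for logarithmic depth.

### 1.2 Proof Ideas

**Compress or construct.** Consider decompositions
$$X=E+ACB,$$
where $E,A,B$ are sparse and $C$ is an arbitrary square matrix whose order is $K$ times smaller than that of $X$. All our results follow from finding one matrix that has no such decomposition.

Given $X$, an NP oracle either finds a decomposition or reports that $X$ is the matrix we want. In the first case we continue with $C$, and eventually obtain a short encoding of $X$. This use of the oracle as a compressor is familiar from the work of Korten [Kor21].

We then follow the algorithmic method of Williams [Wil13], as do [AC19, BHPT20]. A nondeterministic computation of length $N^2$ can be checked with $N^{o(1)}$ sums and products of $N\times N$ matrices. Suppose that every matrix we meet can be compressed, and that identities between compressed matrices can be verified in time $N^{2-\Omega(1)}$. Then the nondeterministic time hierarchy theorem fails.

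**A win-win at every size.** The difficulty is to verify an identity such as $XY=Z$ without randomness. Checking it column by column takes quadratic time. We use the compressor again inside the verification. At order $n$, either we meet an indecomposable matrix, or we reduce the identity to $K^{1.1}$ identities of order $n/K$. Quadratic time corresponds to $K^2$ such identities, so repeating the reduction saves a polynomial factor. The hierarchy theorem therefore forces the compressor to fail at one of the orders.

### 1.3 Technical Overview

Let $\Delta$ be the difference between the two sides of an identity. We can write $\Delta=E+UV$, where $E$ is an explicit sparse matrix and $UV$ has inner dimension $O(n/K)$. It suffices to certify that $UV$ is *sparse*. Then $\Delta$ is sparse, and a few matrix-vector products decide whether it is zero.

**Folding.** Let $\phi$ be a quadratic form in two variables that vanishes only at $(0,0)$. Applying $\phi$ entrywise to the two halves of a matrix halves its area and changes its number of nonzero entries by at most a factor of two. After $2\log K$ folds, we are left with one block of order $n/K$.

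**Keeping the rank low.** Folding can increase the rank. We restore it by decomposing the *factors* $U$ and $V$. This changes their product by a product of two sparse matrices, which is visibly sparse. The factors consist of only $O(K)$ blocks, so checking their decompositions takes only $O(K)$ smaller identities. Closure of non-rigidity under products is a standard tool (see, e.g., [DL20]). Here we use the fact that it is cheap to verify.

**Entrywise products.** A direct entrywise product squares the rank, which is too much for the previous step. We instead compute it from ordinary matrix products and simple rearrangements, using the construction of Behrend [Beh46] and Ruzsa and Szemerédi [RS78]. Each step increases the rank by a constant factor. There are $2^{O(\sqrt{\log n})}$ steps, and this determines our choice of $K$.

**Limits of the proof.** By Valiant's depth reduction, Theorem 1.2 with $2^{(\log n)^{1-o(1)}}$ in place of $2^{c\sqrt{\log n}}$ would give a super-linear bound for logarithmic depth. The cost of Behrend's construction prevents our argument from reaching this range.

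## 2 Preliminaries

Logarithms are to base two. Constants may depend on $\mathbb F$.

### 2.1 Matrices and Parameters

The *weight* $|X|$ is the number of nonzero entries of $X$. A matrix is *$s$-sparse* if every row and every column has weight at most $s$. The product of an $s$-sparse and an $s'$-sparse matrix is $ss'$-sparse. An *explicit* matrix is given by the list of its nonzero entries. We write $X\circ Y$ for the entrywise product.

Throughout, $b$ is a sufficiently large integer, and
$$Q=2^b,\qquad N=Q^b=2^{b^2},\qquad K=Q^{50},\qquad t=\lfloor N^{1/40}\rfloor .$$
We often use that $b$, $Q$ and $K$ are all $t^{o(1)}$. The notation $\widetilde O$ hides powers of $\log N$.

**Definition 2.1 (Decomposition).** A *decomposition* of $X\in\mathbb F^{n\times n}$ is an identity $X=E+ACB$ in which $C$ is a square matrix of order $n/K$ and $E,A,B$ are $t$-sparse. If there is none, $X$ is *indecomposable*.

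Since $\mathbb F$ is finite, an NP oracle lets us find a decomposition, or learn that there is none, in polynomial time. The same holds for the other matrix representations used below.

### 2.2 Nondeterministic Time

**Theorem 2.2 (Unary Time Hierarchy [Žák83]).** *There is a unary language in $\mathsf{NTIME}[2^\lambda]\setminus\mathsf{NTIME}[2^\lambda/\lambda]$, where $\lambda$ is the input length.*

**Theorem 2.3 (Succinct Cook–Levin Theorem [Tou01, FLMV05]; see also [Wil14, JMV15]).** *Let $L\in\mathsf{NTIME}[2^\lambda]$. Given an input $x$ of length $\lambda$, one can construct in time $\operatorname{poly}(\lambda)$ a Boolean circuit with $\lambda'=\lambda+O(\log\lambda)$ inputs, where $\lambda'\ge\lambda$, with the following property. On input $i$, the circuit outputs the $i$-th clause of a 3-CNF that is satisfiable if and only if $x\in L$.*

We measure time on nondeterministic random-access machines. Nondeterministic multitape machines simulate them with polylogarithmic overhead [GS89].

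## 3 Rigid Matrices and Circuit Lower Bounds

In this section we derive our results from the following theorem, which is proved in Section 5.

**Theorem 3.1 (Constructing an Indecomposable Matrix).** *There is a deterministic algorithm with an NP oracle that, given $b$, runs in time $\operatorname{poly}(N)$. It outputs either $\bot$ or an indecomposable matrix whose order $n$ is a power of two with $N^{1/4}<n\le N$. For infinitely many $b$, it outputs a matrix.*

In each application we turn this output into a matrix with the required hardness, of some order $m\in[N^{1/45},N]$. This gives an $\mathsf{FP}^{\mathsf{NP}}$ family as follows. On input $1^m$, run the construction for all sufficiently large $b$ with $2^{b^2}\le m^{45}$. Print the first resulting matrix of order $m$, or the zero matrix if there is none. The family is hard for infinitely many $m$.

### 3.1 Rigidity: Proof of Theorem 1.1

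Let $\kappa=KQ$ and $\theta=\lceil N^{1/45}\rceil$. Consider a square matrix $M$ whose order $m$ is a power of two with $\theta<m\le N$. Call it *hard* if $\mathcal R_M(m/8\kappa)>m\theta$.

A hard matrix satisfies Theorem 1.1. Indeed, $m\theta\ge m^{1+1/45}\ge m^{1.02}$. Also $b\le7\sqrt{\log m}$, so $8\kappa\le2^{52b}\le2^{400\sqrt{\log m}}$.

Suppose that $M$ is not hard, and take a matrix of at most $m\theta$ changes that shows this. At most $m/8\kappa$ of its rows, and at most $m/8\kappa$ of its columns, have weight above $8\kappa\theta$. Moving these into the low-rank part gives
$$M=S+P\Gamma,\qquad S\text{ is }8\kappa\theta\text{-sparse},\qquad P\in\mathbb F^{m\times m/2\kappa}.\tag{1}$$

We make the factors sparse by a variant of the recursion of Dvir, Golovnev and Weinstein [DGW19].

**Claim 3.2.** *Let $m$ be a power of two with $\theta/2<m\le N$, and let $P\in\mathbb F^{m\times m/\kappa}$. In polynomial time with an NP oracle, we can find either a hard matrix or a factorization $P=A\Gamma$ in which $A$ is $8\kappa\theta(1+\log m)$-sparse and has at most $(m/\kappa)(1+\log m)$ columns.*

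*Proof.* If $m\le\theta$, take $A=P$ and $\Gamma=I$. Otherwise pad $P$ with zero columns to a square matrix, and stop if that matrix is hard. If it is not, restricting (1) to the original columns gives $P=S+P'\Gamma'$ with $P'\in\mathbb F^{m\times m/2\kappa}$.

Apply the claim, with $m/2$ in place of $m$, to the top and bottom halves of $P'$. Unless we find a hard matrix, we obtain factorizations $A_1\Gamma_1$ and $A_2\Gamma_2$ of the halves. Then
$$P=\big[\,S\mid\operatorname{diag}(A_1,A_2)\,\big]\begin{bmatrix}I\\ \Gamma_1\Gamma'\\ \Gamma_2\Gamma'\end{bmatrix}.$$
The left factor has at most $m/\kappa+2(m/2\kappa)\log m$ columns and is $(8\kappa\theta+8\kappa\theta\log m)$-sparse. There are $O(m)$ recursive calls. ∎

Let $X$ be the indecomposable matrix of order $n$ from Theorem 3.1. If it is not hard, write $X=S+P\Gamma$ as in (1). Pad the inner dimension to $n/\kappa$, and apply Claim 3.2 to $P$ and to $\Gamma^{\mathsf T}$.

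If neither call finds a hard matrix, we obtain $X=S+ACB$. Both dimensions of $C$ are at most $(n/\kappa)(1+b^2)\le n/K$. The matrices $S,A,B$ have sparsity at most $8\kappa\theta(1+b^2)\le t$. After padding with zeros this is a decomposition of $X$, a contradiction. So we find a hard matrix. ∎

### 3.2 Data Structures: Proof of Theorem 1.2

Let $s=\lfloor2^{cb}\rfloor$ and $h=\lceil40s/\gamma\rceil$. Call an $m\times m$ matrix *easy* if it equals $E+AV$, where $A$ has $m'=\lfloor(1-\gamma)m\rfloor$ columns and all rows of $E$ and $A$ have weight at most $s$. For $m\le N$ we have $b\ge\sqrt{\log m}$, so a matrix that is not easy satisfies Theorem 1.2.

**Claim 3.3.** *Given $M\in\mathbb F^{m\times m}$, in polynomial time with an NP oracle we can find either a matrix of order $m$ that is not easy, or an identity $M=E^*+A^*CB^*$ in which $C$ has order $\lfloor(1-\gamma/2)m\rfloor$ and $E^*,A^*,B^*$ are $3sh$-sparse.*

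*Proof.* We may assume that $M$ is easy, say $M=E+AV$. We may also assume that $V^{\mathsf T}$, padded with zero columns, is easy. Restricting to its original columns gives $V^{\mathsf T}=E'+A'V'$ with $V'\in\mathbb F^{m'\times m'}$. Hence
$$M=PR^{\mathsf T}+AV'^{\mathsf T}A'^{\mathsf T},\qquad P=[E\mid A],\quad R=[I\mid E'].$$

The rows of $P$ and $R$ have weight at most $2s$. Call a column index *heavy* if that column has weight above $h$ in $P$ or in $R$. At most $4sm/h\le\gamma m/10$ indices are heavy. Let $P_1,R_1$ consist of the heavy columns and $P_0,R_0$ of the others. The matrix $E^*=P_0R_0^{\mathsf T}$ is $2sh$-sparse, and
$$M=E^*+[A\mid P_1]\cdot\operatorname{diag}(V'^{\mathsf T},I)\cdot[A'\mid R_1]^{\mathsf T}.$$

The rows of $[A\mid P_1]$ and $[A'\mid R_1]$ have weight at most $3s$. In each of these two matrices, split every column of weight $w>h$ into $\lceil w/h\rceil$ columns with disjoint supports and weight at most $h$. Duplicate the corresponding rows or columns of the middle factor, so that the product is unchanged.

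This preserves row weights and adds at most $3sm/h\le\gamma m/10$ columns to each matrix. Both dimensions of the middle factor are now at most $(1-4\gamma/5)m$. Pad with zeros. ∎

Apply the claim to the indecomposable matrix $X$ of order $n$, then to the resulting middle factor, and so on, until the order is at most $n/K$. The number of steps is
$$j\le\lceil(2/\gamma)\ln K\rceil\le100b/\gamma.$$
If every step returns an identity, then
$$X=\sum_{i=1}^{j}A_1\cdots A_{i-1}E_iB_{i-1}\cdots B_1+(A_1\cdots A_j)\,C\,(B_j\cdots B_1).$$
For large $b$ we have $3sh\le2^{3cb}$. So the sum and the two outer products have sparsity at most
$$j\cdot2^{6cbj}\le j\cdot2^{b^2/50}\le t.$$
After padding, this is a decomposition of $X$, a contradiction. Some step therefore returns a matrix that is not easy. Its order lies in $(n/K,n]\subseteq[N^{1/5},N]$. ∎

### 3.3 Series-Parallel Circuits: Proof of Corollary 1.3

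We need a version of Valiant's depth reduction [Val77, Cal08] that applies to all paths and to the definition in Section 1.1. We prove it by breadth-first layering [Bak94]. A similar bound for outerplanar graphs appears in [DS20].

**Lemma 3.4 (Depth Reduction).** *Let $k\ge2$. From a series-parallel circuit with $g$ gates one can remove at most $2g/k$ gates so that every directed path of remaining gates has fewer than $k^k$ vertices.*

*Proof.* Let $\Lambda$ be the largest label. Form an undirected graph on $\{0,\dots,\Lambda\}$ with an edge $\{\ell(u),\ell(v)\}$ for each wire $(u,v)$, together with all edges $\{i,i+1\}$. No two edges cross. *Layer $i$* is the set of labels at distance $i$ from $0$. Number the labels of each layer in increasing order.

For residues $\alpha,\beta$ modulo $k$, delete every label whose layer is congruent to $\alpha$ or whose number is congruent to $\beta$. By averaging, we can choose $\alpha,\beta$ so that at most $2g/k$ gates carry deleted labels. Remove these gates. A path of remaining gates gives an increasing path of undeleted labels, which lies within $k-1$ consecutive layers.

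Suppose that $\{x,y\}$ is an edge and $x<p<y$. Since edges do not cross, every path from $0$ to $p$ passes through $x$ or $y$. The layer of $p$ is therefore greater than the smaller of the layers of $x$ and $y$.

It follows that an increasing path within layers $\ge i$ cannot jump over a label of layer $i$. Its labels in layer $i$ have consecutive numbers, so if none is deleted there are at most $k-1$ of them. They cut the path into at most $k$ subpaths within layers $\ge i+1$. By induction, an undeleted increasing path within $j$ consecutive layers has at most $k^j-1$ vertices. ∎

Take $M_n$ from Theorem 1.2 with $\gamma=1/2$, and a series-parallel circuit for it with $g$ gates. Apply the lemma with $k=\lceil4g/n\rceil+2$. At most $n/2$ gates are removed. Each output is a linear combination of at most $2^{k^k}$ inputs and removed gates.

Let the rows of $V$ be the linear forms computed by the removed gates, padded with zero rows. Then $M_n=E+AV$, where $A$ has $\lfloor n/2\rfloor$ columns and the rows of $E$ and $A$ have weight at most $2^{k^k}$. For the infinitely many $n$ in Theorem 1.2, this forces $k^k>c\sqrt{\log n}$. Hence $k=\Omega(\log\log n/\log\log\log n)$, and the corollary follows. ∎

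## 4 Certified Arithmetic on Compressed Matrices

We use the orders $N,N/K,N/K^2,\dots,n_0$, where $n_0$ is the first term that is at most $N^{1/4}$. All are powers of $Q$. The orders other than $n_0$ are called *large*.

**Encodings.** An *encoding* of order $n_0$ is an explicit $n_0\times n_0$ matrix. An encoding of large order $n$ consists of explicit $t$-sparse matrices $E,A,B$ and an encoding of a matrix $C$ of order $n/K$. It represents $E+ACB$.

An encoding of order $n$ has size $\widetilde O(nt+\sqrt N)$, and its format can be checked in that time. The matrix it represents can be multiplied by a vector, on either side, with $O(nt+\sqrt N)$ field operations.

**Instructions.** At each order $n$ we implement five instructions. The arguments $X,Y$ and all results are encodings of order $n$.

- $\mathsf{Guess}$ returns an arbitrary encoding.
- $\mathsf{Load}(S)$ takes an explicit $n\times n$ matrix with $|S|\le nt^7$ and returns an encoding of it.
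- $\mathsf{Add}(X,Y)$ returns an encoding of $X+Y$.
- $\mathsf{Mult}(X,Y)$ returns an encoding of $XY$.
- $\mathsf{Assert}(X,Y)$ rejects unless the two encodings represent the same matrix.

To multiply by a scalar, we load a scalar matrix and use $\mathsf{Mult}$.

**Provers.** A *prover* for a nondeterministic procedure is a deterministic $\operatorname{poly}(N)$-time algorithm with an NP oracle that supplies the procedure's guesses. It may stop early, but only by exhibiting an indecomposable matrix of a large order. We then say that it is *stuck*.

A prover can expand any encoding into an explicit matrix. Conversely, given an explicit matrix of one of our orders, it can request successive decompositions from the oracle. It then either obtains an encoding or gets stuck.

**Theorem 4.1 (Certified Arithmetic).** *At every order, the five instructions have nondeterministic implementations and provers with the following properties.*

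- **(Soundness.)** *On every branch that does not reject, the returned encoding is correct. For $\mathsf{Assert}$, the two matrices are equal.*
- **(Completeness.)** *Unless it gets stuck, the prover produces a branch that does not reject. For $\mathsf{Assert}$ we assume that the two matrices are equal. For $\mathsf{Guess}$, the result represents any matrix that the prover chooses.*
- **(Efficiency.)** *An instruction of order $N$ takes time at most $N^{1.875+o(1)}$ on every branch.*

We prove the theorem after developing the necessary tools.

### 4.1 Technical Tools

A *partial permutation matrix* is a $1$-sparse matrix with entries in $\{0,1\}$. A *move* is a map
$$X\mapsto P_1XP_2+P_3XP_4$$
on $n\times n$ matrices that never increases weight, where the $P_i$ are partial permutation matrices, possibly zero.

The next lemma is the construction of [Beh46, RS78], written as a matrix program.

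**Lemma 4.2 (Entrywise Products from Matrix Products).** *Let $n=Q^m$ with $1\le m\le b$. For $X,Y\in\mathbb F^{n\times n}$, the matrix $X\circ Y$ is a sum of at most $Q^4$ terms of the form*
$$\mu_3\big(\mu_1(X)\cdot\mu_2(Y)\big).$$
*Each $\mu_i$ is a composition of $O(\log n)$ moves. The moves do not depend on $X,Y$, and each can be constructed in time $\widetilde O(n)$.*

*Proof.* Identify row and column indices with $G=\mathbb Z_Q^m$ through their base-$Q$ digits. Write $d\in G$ as $(Q/2)v+u$, with $v\in\{0,1\}^m$ and $u\in\{0,\dots,Q/2-1\}^m$. Partition $G$ into classes according to the pair $(v,\|u\|_2^2)$. There are at most $2^m\cdot mQ^2\le Q^4$ classes. Every class $D$ satisfies
$$d,d',d''\in D\ \text{ and }\ d+d'=2d''\quad\Longrightarrow\quad d=d'=d''.\tag{2}$$
Indeed, the hypothesis gives $u+u'\equiv2u''\pmod Q$. All coordinates on both sides lie in $[0,Q)$, so equality holds over $\mathbb Z$. Then $\|u-u'\|_2^2=2\|u\|_2^2+2\|u'\|_2^2-4\|u''\|_2^2=0$.

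Define two shears:
$$(\sigma X)(a,y)=X(a,y-a),\qquad(\tau X)(x,d)=X(x-d,d).$$
Each of $\sigma,\sigma^{-1},\tau$ is a composition of $\log n$ moves. For $\sigma$, consider each bit of the row index $a$ in turn. In the rows where that bit is $1$, translate the columns by the element of $G$ that the bit stands for. This step has the form $X\mapsto P_0X+P_1X\Pi$, where $P_0,P_1$ are complementary diagonal projections and $\Pi$ is a permutation matrix. It permutes the entries, so it is a move. The maps $\sigma^{-1}$ and $\tau$ are handled in the same way.

Let $\Pi_D$ be the diagonal projection onto $D$, and put
$$Z_D=\sigma(X\Pi_D)\cdot\sigma\big(\tau(Y\Pi_D)\big).$$
The first factor has entry $X(a,d)$ at $(a,a+d)$ for $d\in D$. The second has entry $Y(x-d',d')$ at $(x,x+d')$ for $d'\in D$. All their other entries are zero. So for $d''\in D$, property (2) gives
$$Z_D(a,a+2d'')=\sum_{\substack{d,d'\in D\\ d+d'=2d''}}X(a,d)\,Y(a+d-d',d')=X(a,d'')\,Y(a,d'').$$

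Let $\Theta_D$ have a $1$ in position $(2d,d)$ for each $d\in D$, and zeros elsewhere. By (2), doubling is injective on $D$, so $\Theta_D$ is a partial permutation matrix. We have $(\sigma^{-1}Z_D)\Theta_D=(X\circ Y)\Pi_D$. Now sum over $D$. ∎

We also use a standard test for matrices of small weight. Tests of this kind are used to verify matrix products in [Kün18, BGGW24].

Fix an extension field of $\mathbb F$ whose size is between $N$ and $|\mathbb F|N$, and distinct elements $\alpha_1,\dots,\alpha_N$ in it. These can be found once, in time $\widetilde O(N)$.

**Lemma 4.3 (Zero Test for Small Weight).** *Let $\Delta\in\mathbb F^{n\times n}$ with $n\le N$ and $|\Delta|\le k^2$. Put $v_j=(\alpha_1^j,\dots,\alpha_n^j)^{\mathsf T}$. If $\Delta v_j=0$ and $v_j^{\mathsf T}\Delta=0$ for all $0\le j<k$, then $\Delta=0$.*

*Proof.* Suppose that $\Delta\neq0$. If it has at least $k$ nonzero rows, one of them has weight at most $k$. Otherwise every nonzero column has weight less than $k$. By the Vandermonde determinant, a nonzero vector of weight at most $k$ cannot be orthogonal to all of $v_0,\dots,v_{k-1}$. ∎

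### 4.2 Computing with Sparse and Low-Rank Parts

Fix a large order $n$ and put $r=n/K$. Assume that the instructions of order $r$ are sound and complete. In this subsection and the next, the *cost* of a procedure is the number of order-$r$ instructions it calls.

To *compute* an object means to give a nondeterministic procedure that returns it correctly on every non-rejecting branch, together with a prover that finds such a branch or gets stuck. Whenever a procedure guesses an explicit matrix, it checks the stated sparsity or weight bound.

An *array* is a matrix divided into $r\times r$ blocks, each held as an encoding. A *tall panel* is an $n\times jr$ array and a *wide panel* is a $jr\times n$ array, where $j\le5$. A *small array* has $O(1)$ blocks. Working block by block, each of the following costs $O(K)$:

- adding two panels, or asserting that they are equal;
- multiplying a wide panel by a tall panel, which gives a small array;
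- multiplying a tall panel by a small array, or a small array by a wide panel;
- loading an explicit panel of weight at most $nt^4$, since $nt^4\le rt^7$.

**Lemma 4.4 (Operations on Panels).** *Let $U$ be a tall panel and $V$ a wide panel. The following can be computed at cost $O(K)$.*

1. *The panels $EU$ and $VE$, for any explicit $n\times n$ matrix $E$ with $|E|\le nt^3$.*
2. *If $UV$ is defined, an identity $UV=R+U^*V^*$, where $R$ is explicit with $|R|\le nt^2$, and $U^*,V^*$ are panels with inner dimension $2r$.*

*Proof.* We first compute representations
$$U=S+A\Gamma,\qquad V=S'+\Gamma'B'.$$
Here $S,A,S',B'$ are explicit and $t$-sparse, $A$ is $n\times r$, $B'$ is $r\times n$, and $\Gamma,\Gamma'$ are small arrays. The procedure guesses these objects, loads the sparse ones, and asserts the two equalities. This costs $O(K)$.

The prover pads $U$ with zero columns to order $n$ and requests a decomposition $\widehat E+AC\widehat B$. It takes $S$ and $\Gamma$ to be the restrictions of $\widehat E$ and $C\widehat B$ to the original columns, and encodes the blocks of $\Gamma$. It treats $V$ symmetrically.

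For item 1, use
$$EU=ES+(EA)\Gamma,\qquad VE=S'E+\Gamma'(B'E).$$
Each of $ES,EA,S'E,B'E$ has weight at most $t|E|\le nt^4$. We compute these four matrices explicitly and load them.

For item 2, use
$$UV=SS'+A(\Gamma V)+(S\Gamma')B'.$$
Take $R=SS'$, which is $t^2$-sparse, together with $U^*=[A\mid S\Gamma']$ and $V^*=\begin{bmatrix}\Gamma V\\ B'\end{bmatrix}$. ∎

A *split form* of $X\in\mathbb F^{n\times n}$ is a representation $X=E+UV$, where $E$ is explicit and $U,V$ are panels with inner dimension $2r$. Its *error* is $|E|$. The representation itself is exact.

**Lemma 4.5 (Operations on Split Forms).** *An encoding of order $n$ can be turned into a split form with error at most $nt$, at cost $O(K)$. Given split forms of $X,X'$ with errors $e,e'$, we can compute split forms of the following matrices.*

1. *Any linear combination of $X$ and $X'$, with error at most $e+e'+nt^2$, at cost $O(K)$.*
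2. *The image of $X$ under a move, with error at most $e+nt^2$, at cost $O(K)$.*
3. *$XX'$, if $e,e'\le nt^3$, with error at most $2Knt^6$, at cost $O(K)$.*
4. *$X\circ X'$, if $e,e'\le nt^2$, with error at most $nt^{6+o(1)}$, at cost $O(KQ^4\log n)$.*

*Proof.* For an encoding $E+ACB$, load $A$ and $B$, compute the panel $AC$, and pad with zero blocks. For the four items, write $X=E+UV$ and $X'=E'+U'V'$.

*Item 1.* Combine the explicit parts, concatenate the scaled panels, and apply Lemma 4.4(2).

*Item 2.* Apply the move to $E$ explicitly, which does not increase its weight. The image of $UV$ is $(P_1U)(VP_2)+(P_3U)(VP_4)$. Compute these four panels by Lemma 4.4(1), concatenate them, and apply Lemma 4.4(2).

*Item 3.* At most $r$ columns of $E$ have weight above $Kt^3$. Write $E=E_0+HJ$, where the $n\times r$ matrix $H$ lists these columns, the $r\times n$ zero-one matrix $J$ returns them to their positions, and all columns of $E_0$ have weight at most $Kt^3$. Load $H$ and $J$, and put $\widehat U=[U\mid H]$ and $\widehat V=\begin{bmatrix}V\\ J\end{bmatrix}$. Then $X=E_0+\widehat U\widehat V$, so
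$$XX'=E_0E'+(E_0U')V'+\widehat U\big(\widehat VE'+(\widehat VU')V'\big).$$
The first term takes at most $Kt^3|E'|\le Knt^6$ multiplications to compute explicitly, and this also bounds its weight. By Lemma 4.4(1), we can compute the other two terms as a product of panels with total inner dimension $5r$. Apply Lemma 4.4(2).

*Item 4.* Run the program of Lemma 4.2 using items 1–3. The inputs to each matrix product have error $O(nt^2\log n)\le nt^3$. Each of the at most $Q^4$ terms therefore has error $O(Knt^6)$, and their sum has error $O(Q^4Knt^6)=nt^{6+o(1)}$. ∎

### 4.3 Certifying That a Low-Rank Matrix Has Small Weight

**Lemma 4.6 (Weight Test).** *Let $U,V$ be a tall and a wide panel with inner dimension $2r$. There is a nondeterministic test of cost $KQ^4b^{O(1)}$ with the following properties.*

- **(Soundness.)** *If the test accepts, then $|UV|\le4K^2nt^7$.*
- **(Completeness.)** *If $|UV|\le2nt^7$, the prover makes the test accept or gets stuck.*

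*Proof.* Choose an irreducible polynomial $z^2+\alpha z+\beta$ over $\mathbb F$. The form $\phi(x,y)=x^2+\alpha xy+\beta y^2$ vanishes on $\mathbb F^2$ only at $(0,0)$.

Put $h=2\log K$. Choose rectangles of positions $\Omega_0\supset\Omega_1\supset\dots\supset\Omega_h$, each the top half or the left half of the previous one. Here $\Omega_0$ contains all $n^2$ positions and $\Omega_h$ is the top left $r\times r$ block.

**The test.** Set $L_0=UV$. For $j=1,\dots,h$, regard $L_{j-1}$ as a split form with error zero, and do the following.

1. Let $X$ be the restriction of $L_{j-1}$ to $\Omega_j$. Let $X'$ be its restriction to $\Omega_{j-1}\setminus\Omega_j$, translated onto $\Omega_j$. Both are $n\times n$ matrices that vanish outside $\Omega_j$. Each is obtained by one move, so we can compute split forms with error at most $nt^2$.
2. By Lemma 4.5, compute a split form $R_j+U_jV_j$ of
$$\Phi_j=X\circ X+\alpha\,X\circ X'+\beta\,X'\circ X'.$$
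3. Set $L_j=U_jV_j$.

Finally, compute the top left block of $L_h$ with $O(1)$ instructions. Guess an explicit $r\times r$ matrix $Y$ with $|Y|\le3nt^7$. Write it as a sum of $3K$ matrices of weight at most $rt^7$, load these, and add them. Assert that the result equals the top left block of $L_h$.

The cost is $O(hKQ^4\log n)=KQ^4b^{O(1)}$.

**Analysis.** Each $R_j$ has weight at most $nt^{6+o(1)}$, so $\sum_j|R_j|\le nt^7$. Let $w_j$ be the number of nonzero entries of $L_j$ inside $\Omega_j$. The matrix $\Phi_j$ vanishes outside $\Omega_j$, and the choice of $\phi$ gives $w_{j-1}/2\le|\Phi_j|\le w_{j-1}$. Since $L_j=\Phi_j-R_j$,
$$w_j\le w_{j-1}+|R_j|\qquad\text{and}\qquad w_{j-1}\le2\,(w_j+|R_j|).$$

If $w_0\le2nt^7$, the first inequality gives $w_h\le3nt^7$, so the prover can supply $Y$. If the test accepts, then $w_h\le3nt^7$, and the second inequality gives
$$w_0\le2^h\Big(w_h+\sum_j|R_j|\Big)\le4K^2nt^7.\qquad∎$$

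### 4.4 Implementing the Instructions: Proof of Theorem 4.1

We use induction on the order. At order $n_0$, every instruction is carried out explicitly in time $\widetilde O(n_0^3)$.

Let $n$ be large. $\mathsf{Guess}$ guesses an encoding and checks its format. For $\mathsf{Load}$, $\mathsf{Add}$ and $\mathsf{Mult}$, we guess an encoding $Z$ of the result, and the prover supplies an encoding of the correct matrix. It remains to verify that $\Delta=0$, where $\Delta$ is, respectively,
$$Z-S,\qquad Z-X-Y,\qquad Z-XY.$$
For $\mathsf{Assert}$ we take $\Delta=X-Y$. The verification has three steps.

1. Compute a split form $\Delta=E+UV$ with $|E|\le2nt^7$, using Lemma 4.5. For $\mathsf{Load}$, simply subtract $S$ from the explicit part of a split form of $Z$.
2. Run the test of Lemma 4.6 on $U,V$.
3. Run the test of Lemma 4.3 on $\Delta$ with $k=\lceil\sqrt n\,t^4\rceil$. Compute the matrix-vector products deterministically, from $S$ and the encodings of $X,Y,Z$.

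**Soundness.** If the first two steps do not reject, then
$$|\Delta|\le2nt^7+4K^2nt^7\le nt^8\le k^2.$$
If the third step also accepts, Lemma 4.3 gives $\Delta=0$.

**Completeness.** If $\Delta=0$, then $UV=-E$ has weight at most $2nt^7$. The prover therefore passes the second step or gets stuck. The third step accepts.

**Efficiency.** One instruction of order $n$ calls at most
$$KQ^4b^{O(1)}\le KQ^5=K^{1.1}$$
instructions of order $n/K$. Outside these calls, the first two steps perform $t^{o(1)}$ operations on explicit matrices, each in time $\widetilde O(nt^7)$. The third step performs $2k$ matrix-vector products, each in time $\widetilde O(nt^7+\sqrt N)$. The time spent outside recursive calls is thus $\widetilde O(n\sqrt N\,t^{11})$.

An instruction of order $N$ leads to at most $(N/n)^{1.1}$ instructions of order $n$. Each large order therefore contributes time
$$\widetilde O\big((N/n)^{1.1}\cdot n\sqrt N\,t^{11}\big)\le N^{1.1+0.5+0.275+o(1)}=N^{1.875+o(1)}.$$
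There are at most $b$ large orders. The order $n_0$ contributes $\widetilde O(N^{1.1}n_0^{1.9})\le N^{1.575+o(1)}$.

The prover simulates one branch and does $\operatorname{poly}(N)$ work for each guess, so it runs in time $\operatorname{poly}(N)$. ∎

## 5 Constructing an Indecomposable Matrix

Let $L$ be the unary language of Theorem 2.2. On input $1^\lambda$, let $\psi$ be the 3-CNF with $2^{\lambda'}$ clauses given by Theorem 2.3. Let $b=b(\lambda)$ be the least integer with $2b^2\ge\lambda'+2$. Then
$$2^{\lambda'+2}\le N^2\le2^{\lambda+O(\sqrt\lambda)}.$$

### 5.1 Checking Satisfiability with Matrix Instructions

**Lemma 5.1.** *There is a nondeterministic procedure, running in time $N^{1.875+o(1)}$, that accepts only if $\psi$ is satisfiable. If $\psi$ is satisfiable, a prover makes the procedure accept or gets stuck.*

*Proof.* Number the positions of an $N\times N$ matrix in row-major order by strings $z$ of $2b^2$ bits. We view a zero-one matrix as a Boolean function of $z$.

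**Available operations.** Each of the following takes $N^{o(1)}$ instructions of order $N$.

- *The constant $1$, and any bit of $z$.* These matrices have rank one. Each is the product of a matrix with one nonzero column and a matrix with one nonzero row, and both factors can be loaded.
- *Negation and conjunction.* Use subtraction and Lemma 4.2. We can therefore evaluate any Boolean circuit of size $\operatorname{poly}(b)$ at all positions simultaneously.
- *The map $f(z)\mapsto f(z\oplus e_i)$, which flips the $i$-th bit of the position.* This permutes the rows or the columns.
- *The map $f(z)\mapsto f(z+1)$, with value $0$ at the last position.* This is a move. One term shifts the columns, and the other carries the first entry of each row to the end of the preceding row.

We can also sort $N^2$ records of $\operatorname{poly}(b)$ bits, held one per position with one matrix for each bit. Batcher's bitonic network [Bat68] has $O(b^4)$ layers. Each layer compares $z$ with $z\oplus e_i$ for a fixed $i$, in a direction determined by at most one other bit of $z$. The operations above implement such a layer.

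**The procedure.** We check consistency by sorting, as is standard for near-linear simulations (see, e.g., [GS89]). Assign a literal occurrence of $\psi$ to each position $z$. The last two bits select one of the three literals of a clause, with the fourth value repeating the first literal. The preceding $\lambda'$ bits select the clause, and any other bits are ignored.

1. Use the circuit from Theorem 2.3 to compute, at each position $z$, the variable name $v(z)$ and the sign of its literal.
2. Guess a matrix $W$ and assert that $W\circ W=W$. Its entries are then Boolean. We regard $W(z)$ as a value for the variable $v(z)$.
3. Check that each group of four positions that differ only in the last two bits contains a satisfied literal.
4. Sort the records $(v(z),W(z))$ lexicographically. Check that no two consecutive records have the same name and different values.

For each check, we compute the matrix of violations and assert that it is zero.

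**Analysis.** The procedure uses $N^{o(1)}$ instructions of order $N$, so Theorem 4.1 gives the time bound. Suppose that it accepts. By step 4, $W$ gives each variable a single value, and by step 3 this assignment satisfies $\psi$.

Conversely, suppose that $\psi$ is satisfiable. The prover writes down $\psi$, finds a satisfying assignment with its oracle, and chooses $W$ accordingly. All assertions are then true, and the completeness part of Theorem 4.1 applies. ∎

### 5.2 Proof of Theorem 3.1

Suppose that the prover of Lemma 5.1 gets stuck on only finitely many inputs $1^\lambda\in L$. Then the procedure of that lemma accepts exactly the members of $L$, apart from finitely many inputs. The procedure itself uses no oracle, and its running time is
$$N^{1.875+o(1)}\le2^{0.94\lambda}$$
for large $\lambda$. Hence $L\in\mathsf{NTIME}[2^\lambda/\lambda]$, which contradicts Theorem 2.2.

The prover therefore gets stuck on infinitely many inputs $1^\lambda\in L$. Each time, it exhibits an indecomposable matrix of a large order $n$. Such an order is a power of two with $N^{1/4}<n\le N$.

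Given $b$, our algorithm considers every $\lambda\le2b^2$ with $b(\lambda)=b$. It uses the oracle to test whether the corresponding formula $\psi$ is satisfiable, and if so it runs the prover. It outputs the first matrix on which a prover gets stuck, or $\bot$ if there is none. This takes time $\operatorname{poly}(N)$. Since $b(\lambda)\to\infty$, the algorithm outputs a matrix for infinitely many $b$. ∎
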